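# Almost all Kronecker coefficients are positive and have a #P rule

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Π be the product of the largest hook lengths of three partitions of $n$. We prove that their Kronecker coefficient is positive whenever $\Pi\le c_0n^2$, which is sharp up to the constant. Below this threshold we give a convergent expansion for its logarithm. For every fixed $\delta>0$, we prove that the Kronecker coefficient is in #P on the triples with $\Pi\le n^{2-\delta}$. This solves the Kronecker problem, in its #P formulation, for asymptotically almost all triples. We do the same for stable Kronecker coefficients. The main tool is a zero-free region for Schur functions as polynomials in the power sums.

## 1. Introduction

For $\lambda,\mu,\nu\vdash n$, the Kronecker coefficient is
$$g(\lambda,\mu,\nu)=\frac1{n!}\sum_{\sigma\in S_n}\chi^\lambda(\sigma)\chi^\mu(\sigma)\chi^\nu(\sigma).$$
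Finding a positive rule for $g$ is Problem 10 in Stanley's list [St]. Finding one for the stable coefficients $\bar g$, the structure constants of the basis $\tilde s_\lambda$, is a main goal of Orellana and Zabrocki [OZ]. The standard precise formulation asks whether these numbers are in #P, with partitions given in unary. That is, do they count objects of polynomial size that can be recognized in polynomial time?

### Previous results

*Positive rules.* The most general rules require one partition to be a hook (Blasiak [Bl]) or to have two rows (Lauda and Panova [LP], following [BO, PPS]). Rules for $\bar g$ include the Littlewood–Richardson case, the co-Pieri rule [BDE], and products with one-row shapes [OZ]. To my knowledge, no rule was known on a set of triples of positive density. In general $g$ is a difference of two #P functions [BI], and deciding whether $g>0$ is NP-hard [IMW].

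*Positivity and size.* Write $f^\lambda=\chi^\lambda(1)$. Slonim [Sl] proved that $g\sim f^\lambda f^\mu f^\nu/n!$ when all three dimensions are at least $\sqrt{n!}\,e^{-A\sqrt n}$, with $A$ fixed. Such partitions form a vanishing proportion of all partitions. He also found the asymptotics for three staircases and for three squares, proving a conjecture from [PP]. Saxl's conjecture, proved in [OAI], gives positivity when two of the partitions are staircases.

### New results

Let $L(\lambda)=\lambda_1+\ell(\lambda)-1$ be the largest hook length, so that $\sqrt n\le L(\lambda)\le n$. Put
$$\Pi=L(\lambda)L(\mu)L(\nu),\qquad 
G(q)=\frac1{n!}\sum_{\sigma\in S_n}\chi^\lambda(\sigma)\chi^\mu(\sigma)\chi^\nu(\sigma)\,q^{\,n-\mathrm{cyc}(\sigma)},$$
where $\mathrm{cyc}$ counts cycles. Thus $G(1)=g$ and $G(0)=f^\lambda f^\mu f^\nu/n!$.

**Theorem A.** *Let $c_0=2^{-80}$. For all $\lambda,\mu,\nu\vdash n$, the polynomial $G$ has no zeros in $|q|\le c_0n^2/\Pi$. Consequently,*
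$$\Pi\le c_0n^2\quad\Longrightarrow\quad g(\lambda,\mu,\nu)>0 .$$
*If $\varepsilon=\Pi/(c_0n^2)<1$ and $a_k=[q^k]\log G(q)$, then*
$$g(\lambda,\mu,\nu)=\frac{f^\lambda f^\mu f^\nu}{n!}\exp\Big(\sum_{k\ge1}a_k\Big),\qquad |a_k|\le \frac{n\varepsilon^k}{k}.$$

For example, any three diagrams that fit in a square of side $2^{-28}n^{2/3}$ have $g>0$. If $L(\lambda),L(\mu)\le A\sqrt n$, then $\chi^\lambda\chi^\mu$ contains every $\chi^\nu$ with $L(\nu)\le c_0n/A^2$.

The threshold $n^2$ is optimal. Let $n=a^3$, let $\lambda=\mu$ have $a$ rows of length $a^2$, and let $\nu=(a,\dots,a,a-1,1)$. Then $\Pi\sim n^2$, but $g=0$ because $\ell(\nu)>\ell(\lambda)\ell(\mu)$.

The coefficient $a_k$ involves only character ratios at products of at most $k$ transpositions. For instance, $a_1=C_\lambda C_\mu C_\nu/\binom n2^2$, where $C_\lambda$ is the sum of the contents of $\lambda$. When $\Pi\le n^{2-\delta}$, the terms with $k\le1/\delta$ determine $g$ up to a factor $1+o(1)$.

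**Theorem B.** *Fix a rational $0<\delta<1/2$. On the set $\mathcal D_\delta$ of triples with $\Pi\le n^{2-\delta}$, the function $g$ is in #P.*

**Theorem C.** *Let $\mathcal S$ be the set of triples of partitions such that, with $n$ the largest of the three sizes, all sizes are at least $n-n^{0.9}$ and all hook lengths are at most $n^{0.51}$. On $\mathcal S$, the function $\bar g$ is in #P, and it is positive for large $n$.*

Both sets have density one. Indeed, at most $n\,p(n-m)$ partitions of $n$ have $\lambda_1\ge m$, and the Hardy–Ramanujan formula gives $p(n-m)/p(n)=O(ne^{-m/\sqrt n})$. Hence the proportion of triples of partitions of $n$ outside $\mathcal D_\delta$ is
$$O\big(n^2\exp(-\tfrac12n^{(1-2\delta)/6})\big).$$
The same estimates show that $\mathcal S$ contains a proportion $1-o(1)$ of all triples of partitions of size at most $N$.

All three theorems rest on the following result. We regard symmetric functions as polynomials in independent variables $p_1,p_2,\dots$, where $p_j$ has weight $j$.

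**Theorem D.** *Let $\kappa=2^{-21}$ and $\lambda\neq\varnothing$. If $p_1=1$ and the complex numbers $p_j$ satisfy $|p_j|\le(\kappa/L(\lambda))^{j-1}$ for $j\ge2$, then $s_\lambda(p)\ne0$.*

**Limitations.** The Kronecker problem for all triples remains open. The objects counted in Theorems B and C are explicit, but they are defined by arithmetic conditions and are not tableaux. The constants are not optimized, so the conclusions about $g$ and $\bar g$ concern very large $n$.

**Tools.** We use Asano's contraction [As], in the way familiar from multivariate Schur–Szegő theorems [Hi]. Passing from a zero-free disc to an expansion of the logarithm follows Barvinok [Ba]. We also use the following classical result [RS, Ch. 3].

**Grace–Walsh–Szegő theorem.** *Let $\Phi(a_1,\dots,a_m)$ be symmetric and of degree at most one in each variable. Let $C$ be a closed disc or the complement of an open disc. In the second case, assume that $a_1\cdots a_m$ has nonzero coefficient in $\Phi$. Then for any $a_1,\dots,a_m\in C$ there is $a\in C$ with $\Phi(a_1,\dots,a_m)=\Phi(a,\dots,a)$.*

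## 2. Proof of Theorem D

**Lemma 2.1.** *Let $N\ge1$, and let $\psi$ be a polynomial with $|\psi|\le N/2$ on $|z|\le4R$. Then the Taylor polynomial of $e^\psi$ of order $N$ has no zeros in $|z|\le R$.*

*Proof.* By Cauchy's estimate, the remainder on $|z|\le R$ is at most $e^{N/2}4^{-N}/3<e^{-N/2}\le|e^\psi|$. ∎

Given numbers $b_2,b_3,\dots$ of modulus at most 1, define a linear operator $V$ on $\mathbb C[z]$, coefficientwise in $t$, by
$$Ve^{tz}=\exp\Big(z\Big(t+\sum_{j\ge2}b_jt^j/j\Big)\Big).$$
It preserves degrees and leading coefficients. One example is
$$U:z^k\mapsto z(z-1)\cdots(z-k+1),$$
for which $b_j=(-1)^{j-1}$. Another is $U^{-1}$, for which $b_j=1/(j-1)!$. For every polynomial $F$ and integer $d\ge0$,
$$(UF)(d)=d!\,[z^d]\,F(z)e^z.\tag{1}$$

**Lemma 2.2.** *If $m\ge1$ and $|w-a|\ge\max(4m,\sqrt{8m|w|})$, then $V[(z-a)^m](w)\ne0$.*

*Proof.* Put $x=w-a$. The value in question is $m!\,c_m$, where $\sum c_kt^k=\exp(xt+w\sum_{j\ge2} b_jt^j/j)$. So $c_0=1$ and
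$$kc_k=xc_{k-1}+w\sum_{j=2}^kb_jc_{k-j}.$$
Let $\theta=2m/|x|\le1/2$. We show by induction that $|c_{k-1}|\le\theta|c_k|$ for $1\le k\le m$. By the induction hypothesis, the second term on the right has modulus at most $2\theta|w||c_{k-1}|\le|x||c_{k-1}|/2$. Hence $k|c_k|\ge|x||c_{k-1}|/2$, which completes the induction. In particular $c_m\neq0$. ∎

**Lemma 2.3.** *Let $F\neq0$ have degree at most $M$, where $M\ge1$, and let $r\ge32M$. If $F$ has no zeros in $r/2<|z|<3r/2$, then $F$ and $VF$ have the same number of zeros in $|z|<r$.*

*Proof.* We may assume $F=\prod_{i=1}^m(z-a_i)$ with $m\ge1$. Fix $w$ with $|w|=r$. All the $a_i$ lie in $C=\{a:|a-w|\ge r/2\}$. The expression $(VF)(w)$ is symmetric and multiaffine in the $a_i$, and $a_1\cdots a_m$ has coefficient $\pm1$. So it equals $V[(z-a)^m](w)$ for some $a\in C$. This is nonzero by Lemma 2.2.

The same holds when every $b_j$ is replaced by $sb_j$, for $0\le s\le1$. This deforms $F$ into $VF$ with no zero crossing the circle $|z|=r$. ∎

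*Proof of Theorem D.* Put $N=L(\lambda)$, $\ell=\ell(\lambda)$ and $d_i=\lambda_i+\ell-i$. The $d_i$ are $\ell$ distinct integers in $[1,N]$. The Jacobi–Trudi formula reads
$$s_\lambda=\det(h_{d_i-\ell+k})_{i,k=1}^\ell,\qquad \sum_m h_mz^m=\exp\Big(\sum_j p_jz^j/j\Big).\tag{2}$$

Let $\psi=\sum_{j=2}^Np_jz^j/j$. On $|z|\le2^{10}N$ we have
$$|\psi|\le 2^{9}N\sum_{j\ge2}2^{-11(j-1)}\le N/2 .$$
By Lemma 2.1, the Taylor polynomial $E$ of $e^\psi$ of order $N$ has no zeros in $|z|\le256N$.

For $s\in[0,1]$, let $\mathcal P_s$ be the set of monic polynomials $P$ of degree $\ell$ satisfying
$$[z^{d_i}]\,P(z)E(sz)e^z=0\qquad(1\le i\le\ell).$$
This is a square linear system for the lower coefficients of $P$. Let $\Delta(s)$ be its determinant. By (2),
$$\Delta(1)=\pm s_\lambda(p),\qquad \Delta(0)=\pm s_\lambda(1,0,0,\dots)=\pm f^\lambda/|\lambda|!\ne0.$$
Let $\rho(P)$ denote the largest modulus of a zero of $P$.

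*Claim: no $P\in\mathcal P_s$ has $\rho(P)=64N$.* Suppose that $\rho(P)\le64N$. Then $F=P(z)E(sz)$ has degree at most $2N$ and has no zeros in $64N<|z|\le256N$. By Lemma 2.3 with $r=128N$, the polynomial $UF$ has exactly $\ell$ zeros in $|z|<128N$. By (1), these are $d_1,\dots,d_\ell$, which lie in $|z|\le N$.

We may therefore apply Lemma 2.3 to the polynomial $UF$ and the operator $U^{-1}$, with $r=64N$. It shows that $F$ has $\ell$ zeros in $|z|<64N$. These are zeros of $P$, so $\rho(P)<64N$. This proves the claim.

The unique element of $\mathcal P_0$ is $U^{-1}\prod_i(z-d_i)$, and it has $\rho<64N$ by Lemma 2.3. Suppose that $\Delta$ vanishes in $[0,1]$, and let $s_0$ be its first zero. For $s<s_0$ the unique $P_s\in\mathcal P_s$ varies continuously, so $\rho(P_s)<64N$ by the claim. Thus the $P_s$ are bounded, and as $s\to s_0$ they have a limit point $P\in\mathcal P_{s_0}$ with $\rho(P)\le64N$.

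Since $\Delta(s_0)=0$, the set $\mathcal P_{s_0}$ contains a line through $P$. On this line $\rho$ is continuous and unbounded, so it takes the value $64N$. This contradicts the claim. Hence $\Delta(1)\ne0$. ∎

## 3. Proof of Theorem A

**Lemma 3.1.** *Let $F=\sum F_{kl}x^ky^l$ have degree at most $M\ (\ge1)$ in each variable and no zeros with $|x|\le r$, $|y|\le r'$. Then:*

(a) *$\sum_m\binom Mm^{-1}F_{mm}u^m$ has no zeros in $|u|\le rr'$.*

(b) *$\sum_m m!\,F_{mm}u^m$ has no zeros in $|u|\le rr'/(5M)$.*

*In addition:*

(c) *If $\sum_{m=0}^na_mt^m$ has no zeros in $|t|\le T$, then $\sum_m(n-m)!\,a_mt^m$ has none in $|t|\le Tn/8$.*

*Proof.* (a) Rescale so that $r=r'=1$. Replace $x^k$ by $e_k(x_1,\dots,x_M)/\binom Mk$, and do the same for $y^l$. By the Grace–Walsh–Szegő theorem, the resulting multiaffine polynomial has no zeros in the closed unit polydisc.

If $a+bx+cy+dxy$ has no zeros in the closed unit bidisc, then setting $x=y$ shows that $|d|<|a|$. So $a+du\ne0$ for $|u|\le1$. Apply this contraction to each pair $(x_i,y_i)$ in turn, and then set all the new variables equal to $u$. The result is the polynomial in (a).

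(b) The polynomial
$$\sum_m\binom Mm^2m!\,y^m=y^M\,U[(z+1/y)^M](M)$$
has no zeros in $|y|\le1/(5M)$, by Lemma 2.2. Multiply it by the polynomial of (a), written in the variable $x$, and apply (a) to the product.

(c) By Lemma 2.1, $\sum_{m\le n}y^m/m!$ has no zeros in $|y|\le n/8$. Multiply it by $\sum a_mx^m$ and apply (a) with $M=n$. ∎

For $\varphi_1,\varphi_2,\varphi_3$ homogeneous of weight $n$, put
$$\tau(\varphi_1,\varphi_2,\varphi_3)=\sum_{\alpha\vdash n}z_\alpha^2\prod_{i=1}^3[p_\alpha]\varphi_i,\qquad z_\alpha=\prod_jj^{m_j(\alpha)}m_j(\alpha)!,$$
where $m_j(\alpha)$ is the number of parts equal to $j$. Write $(\lambda^1,\lambda^2,\lambda^3)=(\lambda,\mu,\nu)$ and $\mathbf s=(s_\lambda,s_\mu,s_\nu)$. Since $[p_\alpha]s_\lambda=\chi^\lambda(\alpha)/z_\alpha$, we have $g=\tau(\mathbf s)$.

We prove a stronger form of Theorem A, in which cycles longer than a cutoff $J$ are recorded by free variables. Fix $1\le J\le n$. Expand any polynomial $\varphi$ of weight at most $n$ as
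$$\varphi=\sum_{k,\gamma}p_1^k\,p_\gamma\,\varphi^{k,\gamma}(p_{J+1},\dots,p_n),$$
where $\gamma$ runs over partitions with all parts in $[2,J]$. Put $\varphi^\gamma=\sum_k\varphi^{k,\gamma}$. For three sets of variables $v^i=(v^i_j)_{J<j\le n}$, define
$$Z[\varphi_1,\varphi_2,\varphi_3](q;v)=\sum_{k,\gamma}k!^2z_\gamma^2\,q^{|\gamma|-\ell(\gamma)}\,\varphi_1^{k,\gamma}(v^1)\,\varphi_2^{\gamma}(v^2)\,\varphi_3^{\gamma}(v^3).\tag{3}$$
Finally, set
$$r_i=\frac{\kappa}{L(\lambda^i)},\qquad T=\frac{64}{n^2},\qquad R^1_j=r_1^{j-1}T^{-j},\qquad R^2_j=r_2^{j-1},\qquad R^3_j=r_3^{j-1}.$$

**Proposition 3.2.** *If $|q|\le c_0n^2/\Pi$ and $|v^i_j|\le R^i_j$ for all $i,j$, then $Z[\mathbf s](q;v)\ne0$.*

*Proof.* By Theorem D, the product $\prod_is_{\lambda^i}(1,x^i_2,\dots,x^i_J,v^i)$ is nonzero when all $|x^i_j|$ and $|v^i_j|$ are at most $r_i^{j-1}$. Its degree in $x^i_j$ is at most $\lfloor n/j\rfloor$.

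For each $j\in[2,J]$, apply Lemma 3.1(b) twice, with the other variables held fixed, to merge $x^1_j,x^2_j,x^3_j$ into one variable $u_j$. We obtain
$$\sum_\gamma\ \prod_j m_j(\gamma)!^2\,u_j^{m_j(\gamma)}\ \prod_is_{\lambda^i}^\gamma(v^i)\ne0$$
whenever $|u_j|\le j^2(r_1r_2r_3)^{j-1}/(25n^2)$ and $|v^i_j|\le r_i^{j-1}$.

Now let $q,v$ be as in the statement, and let $|t|\le T$. Since $T|q|\le2^{-11}r_1r_2r_3$, we have
$$|t^jq^{j-1}|\le (r_1r_2r_3)^{j-1}/(32n^2)\qquad(j\ge2).$$
We may thus substitute $u_j=j^2t^jq^{j-1}$ and replace $v^1_j$ by $t^jv^1_j$. Since $s_\lambda^{k,\gamma}$ is homogeneous of weight $n-k-|\gamma|$, this gives
$$\sum_{k,\gamma}t^{n-k}z_\gamma^2\,q^{|\gamma|-\ell(\gamma)}s_\lambda^{k,\gamma}(v^1)\,s_\mu^\gamma(v^2)\,s_\nu^\gamma(v^3)\ne0\qquad(|t|\le T).$$
Apply Lemma 3.1(c) twice. This multiplies the coefficient of $t^{n-k}$ by $k!^2$, and the result has no zeros in $|t|\le Tn^2/64=1$. Set $t=1$. ∎

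*Proof of Theorem A.* Take $J=n$. There are no variables $v$, and $Z[\mathbf s]=G$ because $z_{\gamma\cup1^k}=k!\,z_\gamma$. This proves the first assertion.

If $\varepsilon\le1$, then $G$ is a real polynomial with $G(0)>0$ and no zeros in $[0,1]$. So $g=G(1)>0$. Moreover $G(q)=G(0)\prod_i(1-\theta_iq)$ with fewer than $n$ factors and $|\theta_i|<\varepsilon$. Hence $a_k=-\sum_i\theta_i^k/k$, and the expansion follows. ∎

## 4. Proof of Theorem B

Set $J=\lceil40/\delta\rceil$ and $q=1$, and omit $q$ from (3). Since finitely many inputs can be tabulated, we assume throughout that $n$ is large in terms of $\delta$.

We construct a rational matrix whose entries sum to $g$. One column sum dominates all the others, every row sum is an integer, and the number of entries is far smaller than $g$. Rounding this matrix gives the rule.

### Step 1. Estimates

Let $Z_0=Z[\mathbf s](0)$. With $q$ restored, $Z[\mathbf s](q;0)$ is a real polynomial of degree at most $n$ with constant term $f^\lambda f^\mu f^\nu/n!$. By Proposition 3.2, it has no zeros in $|q|\le2$. Factoring it and using the hook length formula gives
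$$Z_0\ \ge\ 2^{-n}\,\frac{f^\lambda f^\mu f^\nu}{n!}\ \ge\ \frac{n!^2}{(2\Pi)^n}\ \ge\ n^{\delta n/2}.\tag{4}$$

The total degree of (3) in $v$ is at most $3n/J\le n$. If all $|v^i_j|\le R^i_j/n$, then $u\mapsto Z[\mathbf s](uv)$ has no zeros in $|u|\le n$. For such $v$, therefore,
$$|Z[\mathbf s](v)|\le(1+1/n)^nZ_0\le3Z_0.\tag{5}$$
Finally, $r_1r_2r_3/T\ge n^{\delta/2}$. So for $j>J$,
$$R^1_jR^2_jR^3_j=T^{-1}(r_1r_2r_3/T)^{j-1}\ge n^{20}.\tag{6}$$

### Step 2. The columns

Let
$$D=\sum_{J<j\le n}j^2\,\frac{\partial^3}{\partial v^1_j\,\partial v^2_j\,\partial v^3_j}.$$
For any polynomial $F$ we have $(e^DF)(0)=\sum_\beta z_\beta^2\,[v^1_\beta v^2_\beta v^3_\beta]F$, where $\beta$ runs over partitions with parts in $(J,n]$. Since $z_{\beta\cup\gamma\cup1^k}=z_\beta z_\gamma k!$, every triple $\varphi$ of homogeneous polynomials of weight $n$ satisfies
$$\tau(\varphi)=\sum_{0\le r\le n/J}\frac1{r!}\,(D^rZ[\varphi])(0).\tag{7}$$

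For a one-variable polynomial $F$ of degree at most $2n$, Lagrange interpolation gives
$$F'(0)=\sum_{0<|k|\le n}\epsilon_kF(k),\qquad \epsilon_k=\frac{(-1)^{k+1}\,n!^2}{k\,(n-k)!\,(n+k)!},\qquad|\epsilon_k|\le1.$$
Let $\Omega$ be the set of tuples $\omega=(j,k_1,k_2,k_3)$ with $J<j\le n$ and $0<|k_i|\le n$. Let $v_\omega$ be the point with $v^i_j=k_iR^i_j/n^3$ for $i=1,2,3$ and all other coordinates zero. Put
$$w_\omega=\frac{j^2n^9\,\epsilon_{k_1}\epsilon_{k_2}\epsilon_{k_3}}{R^1_jR^2_jR^3_j}.$$
Then $(DF)(v)=\sum_\omega w_\omega F(v+v_\omega)$ for every $F$ of degree at most $n$. Also $|\Omega|\le8n^4$, and $|w_\omega|\le n^{-9}$ by (6).

Let $B$ be the set of words $b=\omega_1\cdots\omega_r$ over $\Omega$ of length $|b|=r\le n/J$, including the empty word. Define the trilinear forms
$$\tau_b(\varphi)=\frac{w_{\omega_1}\cdots w_{\omega_r}}{r!}\,Z[\varphi](v_{\omega_1}+\dots+v_{\omega_r}).$$
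By (7), $\tau=\sum_b\tau_b$. Put $g_b=\tau_b(\mathbf s)\in\mathbb Q$. The evaluation points lie in the range of (5), so
$$g=\sum_bg_b,\qquad g_\varnothing=Z_0,\qquad |g_b|\le3n^{-9|b|}Z_0,\qquad|B|\le n^{5n/J}\le n^{\delta n/8}.\tag{8}$$

### Step 3. The rows

Let $\zeta$ be a primitive root of unity of order $2n(2n+1)$, and let $K=\mathbb Q(\zeta)$. Let $\pi:K\to\mathbb Q$ take the coefficient of $1$ in the power basis. This map is $\mathbb Q$-linear, fixes $\mathbb Q$, and sends $\mathbb Z[\zeta]$ into $\mathbb Z$.

Let $X$ be the disjoint union of the $(2n+1)$-th roots of unity, given sign $+1$, and the $2n$-th roots of unity, given sign $-1$. If $\deg F<2n$ and $0\le d<2n$, then
$$[x^d]F=\sum_{\xi\in X}\mathrm{sg}(\xi)\,\xi^{-d}F(\xi).$$
Indeed, the two parts of the sum contribute $2n+1$ and $-2n$ times the coefficient. The point of this formula is that it has no denominators.

Put $H(x)=\sum_{m\le n}h_mx^m$. Row $i$ of the determinant (2) equals
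$$\sum_{\xi\in X}\mathrm{sg}(\xi)\,\xi^{-d_i}H(\xi)\cdot(\xi^{\ell-1},\dots,\xi,1).\tag{9}$$
Expand the determinant by multilinearity and take the part of weight $n$. This gives
$$s_\lambda=\sum_{\xi\in X^\ell}c_\lambda(\xi)\,H_n^\xi,\qquad H^\xi_m=\sum_{\alpha\vdash m}\frac{p_\alpha(\xi)}{z_\alpha}\,p_\alpha.\tag{10}$$
Here $p_\alpha(\xi)$ is the power sum evaluated at $\xi_1,\dots,\xi_\ell$, and
$$c_\lambda(\xi)=\det(\xi_i^{\ell-k})\prod_i\mathrm{sg}(\xi_i)\,\xi_i^{-d_i}\in\mathbb Z[\zeta].$$

Let $A=X^{\ell(\lambda)}\times X^{\ell(\mu)}\times X^{\ell(\nu)}$. Each of the three lengths is at most $\Pi/n\le n^{1-\delta}$, so $|A|\le2^n$. For $a=(\xi^1,\xi^2,\xi^3)\in A$, put
$$c(a)=\prod_ic_{\lambda^i}(\xi^i),\qquad \mathbf H^a_m=(H_m^{\xi^1},H_m^{\xi^2},H_m^{\xi^3}).$$
Our matrix is
$$W(a,b)=\pi\big(c(a)\,\tau_b(\mathbf H^a_n)\big)\qquad(a\in A,\ b\in B).$$

By (10), column $b$ sums to $g_b$. Row $a$ sums to $\pi(c(a)\tau(\mathbf H^a_n))$. This is an integer, because
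$$\tau(\mathbf H_n^a)=\sum_{\alpha\vdash n}\frac{p_\alpha(\xi^1)p_\alpha(\xi^2)p_\alpha(\xi^3)}{z_\alpha}=h_n\big((\xi^1_i\xi^2_j\xi^3_k)_{i,j,k}\big)\in\mathbb Z[\zeta].$$

### Step 4. Partial sums

Order $A$ lexicographically. Order $B$ first by length and then lexicographically.

**Lemma 4.1.** *The numbers $g_b$, and the sums of $W$ over any initial segment of a row or column, can be computed in polynomial time.*

*Proof.* The field $K$ has degree $O(n^2)$. Arithmetic and determinants over $K$ take polynomial time: compute with rational polynomials in $\zeta$ and reduce modulo the cyclotomic polynomial.

Suppose that $\varphi_1,\varphi_2,\varphi_3$ have weight at most $n$ and can be evaluated at rational points in polynomial time. For rational $v$, interpolation in $p_1,\dots,p_J$ on the grid $\{0,\dots,n\}^J$ gives all the values $\varphi_i^{k,\gamma}(v^i)$. Since $J$ is fixed, $Z[\varphi](v)$ and $\tau_b(\varphi)$ can be computed in polynomial time. By (2), this applies to $g_b$.

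An initial segment of $A$ or $B$ is a disjoint union of polynomially many sets, each consisting of all words of a given length with a given prefix. It suffices to sum over one such set.

*Columns.* Fix $b$ and a prefix of $a$. By trilinearity, the sum is $\pi(\tau_b(\varphi))$. Here $\varphi_i$ is the weight-$n$ part of the determinant (2) for $\lambda^i$, with some rows replaced by single terms of (9). To evaluate $\varphi_i$, substitute $t^jp_j$ for $p_j$ in that determinant and interpolate in $t$, in which the degree is at most $n^2$.

*Rows.* Fix $a$, a length $r$, and a prefix $\omega_1\cdots\omega_i$. The sum is
$$\frac{w_{\omega_1}\cdots w_{\omega_i}}{r!}\;\pi\Big(c(a)\,\big(D^{r-i}Z[\mathbf H^a_n]\big)(v_{\omega_1}+\dots+v_{\omega_i})\Big).$$
We have $\sum_m H^\xi_mt^m=\exp\big(\sum_jp_j(\xi)p_jt^j/j\big)$. So $H^\xi_m$ can be evaluated in polynomial time, and $\partial H^\xi_m/\partial p_j=p_j(\xi)H^\xi_{m-j}/j$. Consequently
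$$D^kZ[\mathbf H^a_n]=\sum_{s=0}^n Z[\mathbf H^a_{n-s}]\cdot[t^s]\Big(\sum_{J<j\le n}p_j(\xi^1)p_j(\xi^2)p_j(\xi^3)\frac{t^j}j\Big)^k,$$
which can be evaluated in polynomial time. ∎

### Step 5. The rule

Define the integers
$$W'(a,b)=\Big\lfloor\sum_{b'\le b}W(a,b')\Big\rfloor-\Big\lfloor\sum_{b'<b}W(a,b')\Big\rfloor,$$
$$W''(a,b)=\Big\lfloor\sum_{a'\le a}W(a',b)\Big\rfloor-\Big\lfloor\sum_{a'<a}W(a',b)\Big\rfloor.$$
Each equals $\lfloor W(a,b)\rfloor$ or $\lfloor W(a,b)\rfloor+1$, so $|W'-W''|\le1$. The row sums of $W$ are integers, so telescoping gives $\sum_{a,b}W'(a,b)=g$. Telescoping also gives $\sum_aW''(a,b)=\lfloor g_b\rfloor$.

Put $M_r=\lceil3n^{-9r}Z_0\rceil$, and define
$$m_0=\lfloor Z_0\rfloor-\sum_{1\le r\le n/J}|\Omega|^rM_r-|A||B|,$$
$$m_1(b)=\lfloor g_b\rfloor+M_{|b|},\qquad m_2(a,b)=1+W'(a,b)-W''(a,b).$$
Then
$$\boxed{\,g(\lambda,\mu,\nu)=m_0+\sum_{b\ne\varnothing}m_1(b)+\sum_{a,b}m_2(a,b).\,}\tag{11}$$

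By Lemma 4.1, every term is an integer computable in polynomial time. We have $m_2(a,b)\in\{0,1,2\}$, and $m_1(b)\ge0$ by (8). By (4) and (8),
$$m_0\ \ge\ Z_0-1-3Z_0\sum_{r\ge1}(8n^{-5})^r-(2^n+1)\,n^{\delta n/8}\ \ge\ \tfrac12Z_0\ \ge\ \tfrac12n^{\delta n/2}.\tag{12}$$
Thus $g(\lambda,\mu,\nu)$ counts the following objects:

- the integers $i$ with $1\le i\le m_0$;
- the pairs $(b,i)$ with $b\neq\varnothing$ and $1\le i\le m_1(b)$;
- the triples $(a,b,i)$ with $1\le i\le m_2(a,b)$.

These have polynomial bit length and are recognizable in polynomial time. This proves Theorem B. ∎

## 5. Proof of Theorem C

We again assume that $n$ is large. Littlewood's formula (see [OZ, §6]) states that
$$\bar g(\lambda,\mu,\nu)=\sum g(\alpha,\beta,\gamma)\,c^\lambda_{\sigma\eta\alpha}\,c^\mu_{\rho\eta\beta}\,c^\nu_{\rho\sigma\gamma}.$$
The sum is over all partitions $\rho,\sigma,\eta$ and all $\alpha,\beta,\gamma$ of a common size $k$.

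The coefficient $c^\lambda_{\sigma\eta\alpha}$ counts pairs of Littlewood–Richardson tableaux of shapes $\theta/\sigma$ and $\lambda/\theta$, for some $\theta$, with contents $\eta$ and $\alpha$. Call a compatible choice of all six tableaux a *configuration*. Then $\bar g$ is the sum of $g(\alpha,\beta,\gamma)$ over all configurations.

**Encoding configurations.** The two tableaux inside $\lambda$ are determined by the row lengths of $\sigma$ and by the number of times each letter occurs in each row of each tableau. These numbers form a weak composition of $|\lambda|$ into $\ell(\lambda)+2\ell(\lambda)^2\le3n^{1.02}$ parts. There are at most $(4e\,n^{0.02})^n$ such compositions. The same holds for $\mu$ and $\nu$.

Let $\mathcal C$ be the set of all triples of such compositions. Its size is a product of three binomial coefficients and is at most $n^{0.06n}e^{O(n)}$. The configurations form a subset of $\mathcal C$ that is recognizable in polynomial time.

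**Configurations with $k\ge n^{0.9}$.** Here $L(\alpha)L(\beta)L(\gamma)\le n^{1.53}\le k^{1.7}$. So rule (11) applies to $g(\alpha,\beta,\gamma)$, with $\delta=0.3$.

**Configurations with $k<n^{0.9}$.** Apply the Jacobi–Trudi formula to all three shapes. It gives
$$g(\alpha,\beta,\gamma)=\sum_{u_1,u_2,u_3\in S_k}\mathrm{sgn}(u_1u_2u_3)\,N(u_1,u_2,u_3).$$
Here $N$ counts the multisets of $k$ points of $\{1,\dots,k\}^3$ whose three marginals are $(\alpha_i-i+u_1(i))_i$, $(\beta_i-i+u_2(i))_i$ and $(\gamma_i-i+u_3(i))_i$.

Three permutations and a multiset can be encoded uniquely in $O(k\log k)$ bits, and hence in $n$ bits. So these configurations contribute $\sum_{y\in Y}e(y)$ in total, where $Y=\mathcal C\times\{0,1\}^n$ and $e(y)\in\{0,\pm1\}$ is computable in polynomial time. Note that $|Y|\le n^{0.07n}$.

**A distinguished configuration.** By symmetry, assume $|\lambda|=n$, $|\mu|=n-a$ and $|\nu|=n-b$, where $0\le a,b\le n^{0.9}$. Each diagram is the union of its diagonal hooks, so its Durfee square has side at least $n^{0.49}/2$. The three diagrams therefore share at least $n^{0.98}/4\ge a+b$ cells.

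Let $\sigma$ and $\theta$ consist of the first $a$ and the first $a+b$ cells of $\lambda\cap\mu\cap\nu$, read row by row, and let $\rho=\varnothing$. Numbering the cells of each column of a skew shape $1,2,\dots$ always gives a Littlewood–Richardson tableau. Do this for $\theta/\sigma$, and call the content $\eta$. Then $\eta\subseteq\theta\subseteq\mu$. Do the same for $\lambda/\theta$, $\eta$, $\mu/\eta$, $\sigma$ and $\nu/\sigma$.

This constructs, in polynomial time, a configuration with $k=n-a-b\sim n$. By (12), its term $m_0$ is at least $\frac12k^{0.15k}>|Y|$.

**The rule.** Count the objects of (11) for every configuration with $k\ge n^{0.9}$, but lower $m_0$ by $|Y|$ for the distinguished configuration. Then add $1+e(y)$ objects for each $y\in Y$. The total is $\bar g(\lambda,\mu,\nu)$, and it is positive. All the objects have polynomial size and are recognizable in polynomial time. ∎
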